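\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\ob}{\mathfrak o}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\bk}{\mathbf k}

\begin{document}

\title[Stable singularities with no canonical resolution]{Stable conical singularities of Ricci flow\\ with no canonical resolution}
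\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct simply connected, asymptotically conical shrinking Ricci solitons that are strictly linearly stable and are not K\"ahler. They exist in dimension $6N-11$ for all large $N$, and their number tends to infinity with $N$. Each models the first singularity of an open set of Ricci flows on closed manifolds. We then show that Ricci flow cannot be restarted canonically from their asymptotic cones: up to equivalence, such a cone has either no resolution by a complete Ricci flow on a manifold or orbifold, or uncountably many.

The solitons are close to quotients of intersections of quadrics. For large $N$, their existence and their stability under all deformations reduce to the study of an explicit cubic vector field on $\R^4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

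In dimension three, Ricci flow has a unique continuation through its singularities \cite{BK}. In higher dimensions, Angenent and Knopf \cite{AK} found conical singularities with several continuations. The theory of generic Ricci flow aims to avoid such behavior. It expects that generic flows meet only stable shrinking solitons, and that stable expanding or steady solitons then restart the flow in a canonical way; see the introductions of \cite{NO1,NO2}.

This article shows that the second expectation fails for conical singularities in high dimensions, as long as the continuation is required to be a manifold or an orbifold. The counterexamples are new stable shrinking solitons.

\subsection{Background and motivation}

\subsubsection{Stable shrinking solitons}
Cao, Hamilton and Ilmanen \cite{CHI} defined linear stability through the second variation of Perelman's entropy. Naff and Ozuch \cite{NO1} proved that the four-dimensional blowdown soliton of Feldman, Ilmanen and Knopf \cite{FIK} is strictly linearly stable. Kim and Ozuch \cite{KO} and Shin \cite{Shin} then showed that it models the singularities of an open set of closed flows. Stolarski \cite{Sto} had earlier realized every asymptotically conical shrinker as a singularity model of some closed flow, without openness.

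The blowdown soliton is K\"ahler, and the proof of its stability uses that structure. Non-K\"ahler conical shrinkers appear in \cite{AK}. To our knowledge, no nonflat example has been shown to be stable, and no nonflat stable conical shrinker was known in any odd dimension.

\subsubsection{Restarting the flow}
The cone of the blowdown soliton is resolved by a K\"ahler expander \cite{FIK}, which is stable \cite{NO2}; see also \cite{LT}. Expanders are used to flow out of conical singularities in \cite{GS,CHL}, and less canonical flows out of cones are constructed in \cite{BCC,DOS}. Along the K\"ahler--Ricci flow, singularities can persist after a contraction \cite{ST}. That phenomenon concerns K\"ahler initial data, which are not generic among Riemannian metrics. The question here is what happens at a singularity that survives every small perturbation.

\subsection{Statement of the main results}

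Let $\St_N$ be the Stiefel manifold of complex $3\times N$ matrices $\omega$ with $\omega\omega^*=1$. Let $G=U(1)\times SO(3)\subset U(3)$ act on it from the left. For an integer $w\ge2$, let $(\zeta,\gamma)\in G$ act on $\C$ by $\zeta^w$, and set
\[
M_{N,w}:=(\St_N\times\C)/G,\qquad L_{N,w}:=\St_N/(\mathbb Z_w\times SO(3)).
\]
Thus $M_{N,w}$ is a complex line bundle over $\St_N/G$, with circle bundle $L_{N,w}$. It is simply connected, it has dimension $6N-11$, and $U(N)$ acts on it from the right.

\begin{theorem}\label{thm:main}
For every $w\geq 2$ and all sufficiently large $N$, the manifold $M_{N,w}$ carries a complete $U(N)$-invariant gradient shrinking Ricci soliton that is asymptotic to a cone $\mathcal C_{N,w}$ over $L_{N,w}$ and is strictly linearly stable.
\end{theorem}

These solitons have odd dimension, so they are not K\"ahler. Since $\pi_1(L_{N,w})=\mathbb Z_w$, the number of distinct examples in dimension $6N-11$ tends to infinity with $N$.

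Linear stability has the expected dynamical meaning. No symmetry is imposed in the next statement.

\begin{theorem}\label{thm:open}
Let $N,w$ be as in Theorem \ref{thm:main}, and let $Z$ be a closed manifold containing the disc bundle of $M_{N,w}$ as a domain, for instance its double. There is a nonempty $C^4$-open set of metrics on $Z$ whose Ricci flows have the following properties.
\begin{enumerate}
\item The flow has a Type I singularity at a finite time $T$.
\item For suitable base points, $(T-t)^{-1}g(t)$ converges smoothly to the soliton of Theorem \ref{thm:main} as $t\uparrow T$.
\item $(Z,g(t))$ converges in the Gromov--Hausdorff sense to a space that is smooth away from one point. The tangent cone at that point is $\mathcal C_{N,w}$.
\end{enumerate}
\end{theorem}

We next ask how the flow can leave this cone. Write $r$ for its radial function.

\begin{definition}
A \emph{resolution} of a cone $\mathcal C$ is a complete Ricci flow $(Y,g(t))_{t>0}$ on a connected manifold or orbifold, with an open embedding $\iota:\{r>0\}\to Y$, such that $Y\setminus\iota(\{r>1\})$ is compact and $\iota^*g(t)\to g_{\mathcal C}$ in $C^\infty_{\rm loc}$ as $t\downarrow0$. Two resolutions are identified if an isometry of flows intertwines their embeddings.
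\end{definition}

Every expanding soliton asymptotic to $\mathcal C$ gives a resolution. The group $U(N)\times\R_+$ of rotations and parabolic rescalings acts on the resolutions of $\mathcal C_{N,w}$.

\begin{theorem}\label{thm:res}
For every $w\ge2$ and all sufficiently large $N$, every resolution of $\mathcal C_{N,w}$ has an uncountable orbit under $U(N)\times\R_+$. In particular, this cone has either no resolution or uncountably many.
\end{theorem}

The same alternative holds within any class of resolutions preserved by the group, such as smooth flows with $|\Rm|\le C/t$. So there are singularities, formed by open sets of closed flows, at which either existence or uniqueness fails for the model problem of restarting the flow.

\begin{remark}
Theorem \ref{thm:res} concerns the cone. It makes no claim about the continuation of a particular closed flow, and it does not say which alternative occurs. We expect that no resolution exists and that a non-orbifold singularity persists. The threshold for $N$ is not explicit, and the four-dimensional classification conjecture of \cite{NO1} remains open.
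\end{remark}

\subsection{Strategy of proof}

\subsubsection{Approximate solitons}
The blowdown solitons live on quotients of a quadric by a circle. We consider quotients by $G$ of an intersection of nine quadrics, depending on a parameter $A$. As $N\to\infty$, each of them solves the soliton equation to leading order. At the next order there is a finite-dimensional obstruction, a cubic vector field $\Psi(A)$. A nondegenerate zero of $\Psi$ gives a formal solution to all orders, which we correct by a Lyapunov--Schmidt argument.

\subsubsection{Stability}
High-dimensional Stiefel manifolds behave like Gaussian spaces, as spheres do in the classical Poincar\'e limit. This confines every possible instability to tensors that are quadratic in the ambient coordinates. Their eigenvalues have size $1/N$, and their signs are those of the eigenvalues of $D\Psi$. To reach the modes that break the symmetry, we treat one column of the Stiefel manifold as an additional parameter.

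\subsubsection{Consequences for the flow}
Theorem \ref{thm:open} follows from a general statement about strictly stable conical shrinkers. Its proof combines weighted $L^2$ estimates with barriers, a scheme used in \cite{Sto}; the four-dimensional precedent is \cite{KO,Shin}. For Theorem \ref{thm:res}, a resolution with countable orbit would be an expanding soliton of cohomogeneity one. We exclude these by an ODE argument.

\subsection{Organization of the article}
Section \ref{sec:model} introduces the model metrics. Part \ref{part:one} proves Theorem \ref{thm:main}, and Part \ref{part:two} proves Theorems \ref{thm:open} and \ref{thm:res}. Curvature computations and the spectrum of $\St_N$ are collected in Part \ref{part:app}.

\section{The model metrics and the linear stability problem}\label{sec:model}

\subsection{Linear stability}
Let $(M,g,f)$ be complete, with bounded curvature and $\Ric+\nabla^2f=\lambda g$ for some $\lambda>0$. Write $L^2_f=L^2(e^{-f}d\mu_g)$ and $L_f=\Delta_f+2R$, where $R(g)=\Ric$. The operator $L_f$ has discrete spectrum in $L^2_f$. The identities
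\[
\dv_fL_f=(\Delta_f+\lambda)\dv_f,\qquad L_f\Ric=2\lambda\Ric,\qquad \dv_f\Ric=0
\]
show that it preserves
\[
\mathcal V:=\{h:\ \dv_fh=0,\ h\perp_{L^2_f}\Ric\}.
\]
On $\mathcal V$, the second variation of Perelman's entropy is a positive multiple of $\langle L_fh,h\rangle_{L^2_f}$. See \cite{CM} and \cite[Section 2]{NO1} for these facts. The soliton is \emph{strictly linearly stable} if all eigenvalues of $L_f$ on $\mathcal V$ are negative.

If $M$ is noncompact and $|\Rm|=O(\mathrm{dist}^{-2})$, Shi's estimates give the corresponding decay of all derivatives of the curvature. The soliton is then smoothly asymptotic to a cone.

\subsection{Quotients of intersections of quadrics}
Fix $w\ge2$ and put $\ep=1/(2N)$. Constants never depend on $N$, and repeated indices are summed.

Let $W$ be the space of Hermitian $3\times3$ matrices. Put $\tau=\frac13\tr$ and $E\circ E'=\frac12(EE'+E'E)$, and give $W$ the inner product $\tau(EE')$. Under conjugation by $G$,
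\[
W=\R\oplus i\mathfrak{so}(3)\oplus\mathrm{Sym}^2_0\R^3 .
\]
Let $E_\alpha$ be an orthonormal basis of $W$. Let $H_1,\dots,H_4$ be one of $\R\oplus i\mathfrak{so}(3)=i\mathfrak g$.

We work in two settings, indexed by $\ell\in\{0,1\}$. In setting $0$, $U=\C$ is the representation of weight $w$. In setting $1$, $U=\C\oplus\C^3$, with the standard action on $\C^3$. Let
\[
V=\mathrm{Mat}_{3\times(N-\ell)}(\C)\oplus U,\qquad z=(x,y),
\]
with the Euclidean metric $\tr(xx^*)+|y|^2$. The two spaces $V$ coincide: in setting $1$ the last column is counted as part of $y$.

Let $\mathcal A$ be the space of $G$-equivariant linear maps $A:W\to\mathrm{Herm}(U)$. Define $q_A:U\to W$ by $\tr(E\,q_A(y))=\langle A(E)y,y\rangle$. Since $w\geq2$, a comparison of $U(1)$-weights shows that there is no nonzero equivariant linear map $U\to W$, and that the equivariant quadratic maps are exactly the $q_A$.

In setting $0$ we have $A(E)=a\,\tau(E)$ and $q_A=\frac a3|y|^2$, with $a\in\R$. In setting $1$ we have $A=a\oplus D$ with $D\in\mathrm{End}_G(W)\cong\R^3$. Define
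\[
P_A=\{z\in V:\ xx^*+q_A(y)=1\}.
\]
Let $g_A$ be the quotient metric on $P_A/G$, and let $X_A=\nabla(|z|^2/2)$. The base point $A_*$ is given by
\[
a=-w,\qquad D=\mathrm{id}.
\]
The two settings give the same manifold $P_{A_*}$.

We identify the manifolds $P_A$ with each other through $x=(1-q_A(y))^{1/2}\omega$. In setting $0$ and for $a<0$, this identifies $P_A/G$ with $M_{N,w}$. The metric $g_A$ is then asymptotically conical, and $X_A=y\cdot\partial_y+O(|y|^{-1})$. In setting $1$ we only work over a small ball $|y|<3r_0$, with $A$ near $A_*$. In both settings, $\chi(|y|)$ is a cutoff equal to $1$ for $|y|\le r_0$ and to $0$ for $|y|\ge2r_0$.

Let $\hat A(E)=E\oplus A(E)$ and $\hat A_\alpha=\hat A(E_\alpha)$, and let $\hat H_a$ denote the action of $H_a$ on $V$. The vectors $\hat A_\alpha z$ span the normal space of $P_A$, and the vectors $i\hat H_az$ span the tangent space of the $G$-orbit. Their Gram matrices
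\[
S_{\alpha\beta}=\tfrac13\langle\hat A_\alpha z,\hat A_\beta z\rangle,\qquad \Sigma_{ab}=\tfrac13\langle\hat H_az,\hat H_bz\rangle
\]
equal the identity plus a quadratic function of $y$. We view $S$ as an endomorphism of $W$, and denote inverses by upper indices. Let $\Pi$ be the projection of $V$ onto the horizontal space. For a quadratic form $T$ on $V$, we write $T|$ for its restriction to that space.

\subsection{Invariant tensors}
Let $\cS$ and $\cX$ be the spaces of smooth $U(N-\ell)$-invariant symmetric $2$-tensors and vector fields. Call $(\xi,0)$ a \emph{bulk vector} if $\xi x^*=0$. Bulk vectors are horizontal, and their orthogonal complement has dimension independent of $N$. By Schur's lemma, each $h\in\cS$ has the form
\begin{equation}\label{eq:form}
h=\big(\langle h_{\rm b}(y)\,dx,dx\rangle+Q(y)(dx\,x^*,dy)\big)\big|,
\end{equation}
where $h_{\rm b}(y)\in W$ and $Q(y)$ is a quadratic form. The \emph{bulk part} $h_{\rm b}$ is determined by the values of $h$ on bulk vectors. Similarly, elements of $\cX$ have the form $(T(y)x,\eta(y))$. In this way $\cS$ and $\cX$ are independent of $N$.

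Let $M^{(j)}$ be the quotient in which $x$ has $j$ columns. It is a component of the fixed set of a reflection of the full quotient, so it is totally geodesic for every invariant metric. Its normal bundle is a sum of copies of $\C^3$, one for each further column, which are permuted by isometries. This has two consequences.
\begin{itemize}
\item[(R1)] Traces such as $\Ric(g)$, $\Delta h$ and $\dv h$ are affine functions of $N$. Their coefficients are differential operators that do not depend on $N$.
\item[(R2)] Any $j$ tangent vectors at a point can be rotated into $M^{(3j+3)}$. So the norms $|\nabla^ih|_{\rm op}$ and $|\nabla^i\Rm|_{\rm op}$, as multilinear forms, are bounded independently of $N$.
\end{itemize}

In setting $0$ we also require invariance under complex conjugation. Off the zero section, the tangent space splits into a radial line, a circle direction, a copy of $\mathrm{Sym}^2_0\R^3$ and the bulk. Elements of $\cS$ are then scalar on these four blocks. Elements of $\cX$ are radial, hence gradient for any invariant metric. With $\langle y\rangle=(1+|y|^2)^{1/2}$, we write $\cS^j$ and $\cX^j$ for the elements satisfying $|\nabla^i\cdot|\le C_i\langle y\rangle^{j-i}$ on $M^{(9)}$ for all $i$.

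\subsection{The soliton equation}
We shall solve
\[
\cE_\ep(g,X):=\ep\Ric(g)+\tfrac12\Lie_Xg-g=0 .
\]
By (R1), $\cE_\ep(g,X)=\cE^0(g,X)+\ep\,\cE^1(g)$ on invariant data. If $X=\ep\nabla f$, the usual linearization of the Ricci tensor gives
\begin{equation}\label{eq:lin}
D\cE_\ep(h,Y)=-\tfrac12\cL h+\tfrac12\Lie_{Y+\mathfrak d(h)}g+\cE_\ep\circ h,
\end{equation}
where $\cL=\ep L_f$ and $\mathfrak d(h)=\ep(\dv h-\frac12\nabla\tr h)$.

For $t\in[0,1]$, define $\Theta_th$ by replacing $(x,y)$ with $(tx,ty)$ in \eqref{eq:form}, leaving $dx$ and $dy$ unchanged. This does not depend on the choice of $Q$. Indeed, a horizontal vector at $z$ is also horizontal at the point $(tx,\sqrt{1-t^2}\,1_3,ty)$, which has three more columns, and $\Theta_th$ is the value of $h$ there. Let $\mathcal D=\partial_t\Theta_t|_{t=1}$.

\begin{lemma}\label{lem:lead}
We have $\cE^0(g_A,X_A)=0$. At $(g_A,X_A)$, as $N\to\infty$,
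\[
\ep\Ric\to\hat A(S^{-1}1)|,\qquad \cL h\to\cL^0h:=-\mathcal Dh+2\hat A(S^{-1}h_{\rm b})|,\qquad \ep\Delta_f\varphi\to-y\cdot\partial_y\varphi
\]
for $h\in\cS$ and invariant functions $\varphi$.
\end{lemma}

The proof is in Appendix \ref{app:curv}. By (R1), each limit has an error equal to $\ep$ times a fixed expression.

\part{Existence and linear stability}\label{part:one}

\section{The obstruction}

This section is local near $y=0$ and applies to both settings. For $F\in\cS$, equivariance gives
\[
F_{\rm b}=F_0+F_2(y)+O(|y|^3),
\]
with $F_0\in\R$ and $F_2$ quadratic. Let $B_F$ be the restriction of $F$ to $U$ at $y=0$. It is a real scalar on each summand of $U$. For such a $B$, put $\varphi_B=\frac12\langle By,y\rangle$. Define
\[
\ob(F):=F_2-F_0\,q_A+q_{B_FA},\qquad h_{\dot A}:=-\hat A(S^{-1}q_{\dot A})|\quad(\dot A\in\mathcal A).
\]
Clearly $\ob(h_{\dot A})=-q_{\dot A}$. Varying $A$ moves $P_A$ with normal velocity $-\frac12\hat A(S^{-1}q_{\dot A})z$. Therefore
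\begin{equation}\label{eq:var}
\partial_{\dot A}\,g_A=h_{\dot A}+\Lie_Yg_A\qquad\text{for some }Y\in\cX .
\end{equation}

\begin{lemma}\label{lem:range}
The map $\ob$ vanishes on $\cL^0h$ and on $\Lie_Yg_A$, for $h\in\cS$ and $Y\in\cX$. Conversely, if $\ob(F)=0$, then $F=\cL^0h+\nabla^2\varphi_B$ on the ball $|y|<3r_0$. The pair $(h,B)$ can be chosen linearly in $F$ and smoothly in $A$. Hence $\ker\ob$ is the range of $D\cE^0$ on this ball.
\end{lemma}

\begin{proof}
From the definition of $S$ we have $S1=1-q_A+q_{A(1)A}$. Let $F=\cL^0h$ and $e=h_{\rm b}(0)$. Then
\begin{equation}\label{eq:bulk}
F_{\rm b}=-y\cdot\partial_yh_{\rm b}+2S^{-1}h_{\rm b}.
\end{equation}
So $F_0=2e$, $F_2=2e(q_A-q_{A(1)A})$ and $B_F=2eA(1)$. This gives $\ob(F)=0$.

Next let $Y=(Tx,\eta)$ and $F=\frac12\Lie_Yg_A$. Then $F_{\rm b}=\frac12(T+T^*)$. By equivariance, $T(0)$ is scalar, $dT(0)=0$, $\eta(0)=0$, and $d\eta(0)$ is a complex scalar on each summand of $U$. The real part of $d\eta(0)$ is $B_F$. Tangency to $P_A$ reads
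\[
T(1-q_A)+(1-q_A)T^*+dq_A(\eta)=0 .
\]
At orders zero and two this gives $F_0=0$ and $F_2=-q_{B_FA}$. Again $\ob(F)=0$.

For the converse, subtract $\cL^0$ of a constant multiple of $|dx|^2$ from $F$ to arrange $F_0=0$. Then subtract $\nabla^2\varphi_B$ to arrange $B_F=0$. Now $\ob(F)=0$ means $F_{\rm b}=O(|y|^3)$.

Since $S^{-1}-1=O(|y|^2)$, the equation $y\cdot\partial_y\Phi=2(S^{-1}-1)\Phi$ with $\Phi(0)=1$ is a regular ODE along rays. It has a smooth invertible solution. Then
\[
E(y)=-\Phi(y)\int_0^1t^{-3}(\Phi^{-1}F_{\rm b})(ty)\,dt
\]
is smooth, vanishes at $0$ and solves \eqref{eq:bulk}. So $F'=F-\cL^0(\langle E\,dx,dx\rangle|)$ has $F'_{\rm b}=0$ and $B_{F'}=0$. It follows that $\Theta_tF'=O(t)$. The tensor $h'=-\int_0^1\Theta_tF'\,\frac{dt}t$ is smooth, has zero bulk part and satisfies $\cL^0h'=F'$.

The last assertion follows by letting $N\to\infty$ in \eqref{eq:lin}.
\end{proof}

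We now describe the obstruction of the first error term. For a Hermitian operator $T=T^0\oplus T^U$ on $V$, with $T^0\in W$, put $[T]=T^U-A(T^0)$. Let
\[
\tau_{\alpha\beta\gamma}=\tau\big(E_\alpha(E_\beta\circ E_\gamma)\big),\qquad c_{ab\alpha}=\tau\big((H_a\circ H_b)E_\alpha\big).
\]
Define $\Psi:\mathcal A\to\mathcal A$ by $\Psi(A)(E_\alpha)=[T_\alpha]$, where
\begin{equation}\label{eq:T}
T_\alpha=-\hat A_\beta\hat A_\alpha\hat A_\beta+(2\hat H_a\hat H_a-\hat A_\beta\hat A_\beta)\circ\hat A_\alpha+2\tau_{\alpha\beta\gamma}\hat A_\beta\hat A_\gamma-2c_{ab\alpha}\hat H_a\hat H_b .
\end{equation}

\begin{proposition}\label{prop:psi}
We have $\ob(\cE^1(g_A))=\frac13q_{\Psi(A)}$.
\end{proposition}

The proof is in Appendix \ref{app:curv}. The next lemma is the algebraic reason for stability.

\begin{lemma}\label{lem:zero}
In setting $0$, $\Psi(a)=2(a-1)(w^2-a^2)$. In setting $1$, $\Psi(A_*)=0$, and $D\Psi(A_*)$ is diagonal with eigenvalues
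\[
-4w(w+1),\qquad-10,\qquad-5,\qquad-\tfrac{15}2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K(E)=\tau\big((H_a\circ H_b)E\big)H_a\circ H_b$. Take $H_4=1$, and let $H_1,H_2,H_3$ be $\sqrt{3/2}$ times the spin-one matrices. Then $\mathcal K$ acts on the three summands of $W$ by $4$, $2$ and $\frac34$. We also have $E_\beta XE_\beta=9\tau(X)$ and $H_aH_a=4$. Substitution in \eqref{eq:T} gives
\[
T^0_\alpha=8E_\alpha-2\mathcal KE_\alpha .
\]

The map $\Psi$ acts separately on the summands of $U$. On $\C$, only $\hat A(1)=a$ and $\hat H_4=w$ are nonzero. So
\[
\Psi(a)=-a^3+(2w^2-a^2)a+2a^2-2w^2=2(a-1)(w^2-a^2),
\]
and $\Psi'(-w)=-4w(w+1)$.

On $\C^3$ with $D=\mathrm{id}$ we have $T^U_\alpha=T^0_\alpha$, so $\Psi=0$. Vary $D$, and write $\dot E_\beta=\dot DE_\beta$. The invariant matrix $\dot E_\beta E_\beta$ is a real scalar $t$. Put $J_\alpha=\dot E_\beta E_\alpha E_\beta+E_\beta E_\alpha\dot E_\beta$. The four terms of \eqref{eq:T} have variations
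\[
-9\tau(\dot E_\alpha)-J_\alpha,\qquad-\dot E_\alpha-2tE_\alpha,\qquad J_\alpha+2tE_\alpha,\qquad0 .
\]
Subtracting $\dot D(T^0_\alpha)$ leaves
\[
-9\tau(\dot E_\alpha)-9\dot E_\alpha+2\dot D\mathcal KE_\alpha .
\]
On the three summands of $W$, this is $\dot E_\alpha$ multiplied by $-10$, $-5$ and $-\frac{15}2$.
\end{proof}

\section{Coercivity away from quadratic tensors}

In this section $M=M_{N,w}$, and $y\in\C$ unless setting $1$ is mentioned. We say that a $U(N)$-invariant pair $(g,f)$ is \emph{close to the model} if
\begin{equation}\label{eq:close}
|\nabla^j(g-g_{A_*})|_{\rm op}\le C\ep\langle y\rangle^{-j}\quad(j\le2),\qquad|\ep\nabla f-X_{A_*}|\le C\ep\langle y\rangle^{-1}.
\end{equation}
Let $\nu$ be the probability measure proportional to $e^{-f}d\mu_g$. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\nu)$, and put
\[
\|h\|_1^2=\|h\|^2+\ep\|\nabla h\|^2,\qquad\mathfrak B(h)=\int\big(2\ep R(h,h)-\ep|\nabla h|^2\big)d\nu .
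\]
In setting $\ell$, let $\bk_i$ be the finite list of tensors
\begin{equation}\label{eq:k}
\ep^{3/2}\Ric,\qquad\nabla^2(\chi\varphi_B),\qquad\ep^{-1/2}\chi h_{\dot A},
\end{equation}
where $B$ and $\dot A$ run through fixed bases and $h_{\dot A}$ is taken at $A_*$.

\begin{proposition}\label{prop:gap}
Let $(g,f)$ be close to the model, with $N$ large.
\begin{enumerate}
\item[(a)] In both settings, $\int|y|^{2j}d\nu\le C_j\ep^j$ for all $j$.
\item[(b)] If $h$ has no $U(N)$-isotypic component of trivial or adjoint type, then $\mathfrak B(h)\le-c\|h\|_1^2$.
\item[(c)] If $h$ is $U(N-\ell)$-invariant, then
\[
\mathfrak B(h)\le-c\|h\|_1^2+C\sum_i\langle h,\bk_i\rangle^2 .
\]
The Gram matrix of the $\bk_i$ and its inverse are bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: concentration.} Lemma \ref{lem:lead} and \eqref{eq:close} give
\begin{equation}\label{eq:drift}
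\ep\Delta_f|y|^2=-2|y|^2+O(\ep),\qquad\big|\nabla|y|^2\big|\le C|y| .
\end{equation}
Integrate by parts against $|h|^2$, as in the weighted Hardy inequality of \cite{CM}. This gives
\begin{equation}\label{eq:hardy}
\int|y|^2|h|^2d\nu\le C\ep\|h\|_1^2 .
\end{equation}
Integrating against $|y|^{2j-2}$ proves (a) in setting $0$, by induction. The last column of $x$ is $(1-q_{A_*})^{1/2}$ times the last column of $\omega$. Under $\nu$, the matrix $\omega$ is uniformly distributed and independent of $y$. This proves (a) in setting $1$.

\emph{Step 2: pointwise comparison.} Represent $h$ by an equivariant map $H=\Pi H\Pi:P_{A_*}\to\mathrm{Sym}^2V$. Let $\pi_W$ be the orthogonal projection of $\mathrm{Sym}^2V$ onto $W\oplus0$. For the model metric, Appendix \ref{app:curv} gives
\begin{equation}\label{eq:point}
|dH|^2=|\nabla h|^2+O(|h|^2),\qquad\ep R(h,h)=|\pi_WH|^2+O(\ep^{1/2}+|y|^2)|h|^2,
\end{equation}
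and $|\ep R(h,h)|\le C|h|^2$.

The connections of $g$ and $g_{A_*}$ differ by $O(\ep)$ in operator norm, and so do their curvature tensors. A $4$-linear form $T$ satisfies $|T(h,h)|\le(\dim M)|T|_{\rm op}|h|^2$, and $\dim M=O(1/\ep)$. So passing to $g$ changes $|h|^2$, $\ep|\nabla h|^2$ and $\ep R(h,h)$ by $O(\ep^{1/2})(|h|^2+\ep|\nabla h|^2)$.

\emph{Step 3: localization.} In the coordinates $(\omega,y)$, the density of $\nu$ is a constant times
\[
\det(1-q_{A_*})^{N-3}e^{-N|z|^2+O(|y|)}=\mathrm{const}\cdot e^{-N|y|^2+O(N|y|^4+|y|)}\qquad(|y|\le1).
\]
Consider the region $|y|\le2N^{-1/3}$. There $\nu$ agrees, up to a factor $1+o(1)$, with the product of the uniform measure on $\St_N$ and the Gaussian measure proportional to $e^{-N|y|^2}dy$. The metric of $P_{A_*}$ agrees with the product metric up to the same factor.

Let $\chi_N$ be a cutoff supported in this region, equal to $1$ for $|y|\le N^{-1/3}$, with $|\nabla\chi_N|\le CN^{1/3}$. Put $Ih=\chi_NH$, a $G$-equivariant map on the product $\St_N\times\C$. On such maps define
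\[
\mathfrak B_0(H)=\int\big(2|\pi_WH|^2-\ep|dH|^2\big)
\]
using the product structure. By \eqref{eq:hardy} and \eqref{eq:point},
\begin{equation}\label{eq:compare}
\mathfrak B(h)\le\mathfrak B_0(Ih)+o(1)\|h\|_1^2,\qquad\|Ih\|^2=\|h\|^2+o(1)\|h\|_1^2 .
\end{equation}

\emph{Step 4: the product problem.} By Appendix \ref{app:stiefel}, the scalar form $\ep\int|du|^2$ is at least $\frac12\|u\|^2$ on the complement of the constants. It is at least $\frac94\|u\|^2$ on the complement of the polynomials of degree at most two in $(\omega,y)$.

Let $\mathcal H$ be spanned by the equivariant constant maps and the equivariant $W$-valued polynomials of degree at most two. Then
\[
\mathfrak B_0(H)\le-\tfrac14\|H\|^2+C\|\pi_{\mathcal H}H\|^2 .
\]
We also have the trivial bound $\mathfrak B(h)\le-\|h\|_1^2+C\|h\|^2$. Taking a convex combination of it with \eqref{eq:compare} gives
\begin{equation}\label{eq:gap}
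\mathfrak B(h)\le-c\|h\|_1^2+C\|\pi_{\mathcal H}Ih\|^2 .
\end{equation}

Every element of $\mathcal H$ comes from forms of total $U(1)$-weight zero and degree at most two. Since $w\ge2$, these are constants, Hermitian forms in $x$ and multiples of $|y|^2$. So $\mathcal H$ contains only the trivial and adjoint representations of $U(N)$. As $I$ is equivariant, (b) follows.

The $U(N-\ell)$-invariant part of $\mathcal H$ has the basis
\[
\ep^{1/2}(1\oplus0),\qquad0\oplus B,\qquad-\ep^{-1/2}(q_{\dot A}\oplus0).
\]
In setting $1$, the last column of $\omega$ is used in $q_{\dot A}$. The Gram matrix of this basis converges to a nondegenerate one, since the moments of $\ep^{-1/2}y$ converge to Gaussian moments.

For the model metric,
\[
\nabla^2\varphi_B=B|-\hat A(S^{-1}q_{BA})|,\qquad\Pi B\Pi=B+O(|y|).
\]
Together with Lemma \ref{lem:lead} and (a), this shows that the maps $I\bk_i$ differ from the basis above by $o(1)$ in $L^2$. Also $\|(1-\chi_N)\bk_i\|=o(1)$. Now (c) follows from \eqref{eq:gap}.
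\end{proof}

\section{Construction of the solitons}\label{sec:exist}

We work in setting $0$. Let $h_1$ be the tensor $h_{\dot A}$ at $A_*$ with $\dot a=1$, and let $\varphi_1=|y|^2/2$.

\subsection{Formal solutions}

\begin{lemma}\label{lem:formal}
Fix $K$. For $a$ near $-w$ there are smooth families
\[
g_{a,\ep}=g_a+\sum_{j=1}^K\ep^jg_a^{(j)},\qquad X_{a,\ep}=X_a+\sum_{j=1}^K\ep^jX_a^{(j)},\qquad p_\ep(a)=\sum_{j=1}^K\ep^{j-1}p_j(a),
\]
with $g^{(j)}_a\in\cS^0$, $X_a^{(j)}\in\cX^{-1}$ and $p_1=\Psi$, such that
\[
\cE_\ep(g_{a,\ep},X_{a,\ep})=-\tfrac\ep3\,p_\ep(a)\,\chi h_1+O(\ep^{K+1})\quad\text{in }\cS^{-2}.
\]
The same bounds hold for derivatives in $a$.
\end{lemma}

\begin{proof}
The coefficient of $\ep^j$ is $D\cE^0(g^{(j)},X^{(j)})+F_j$, where $F_j$ is determined by the earlier terms. It consists of variations of the Ricci tensor and of terms $\Lie_{X^{(i)}}g^{(i')}$ with $i,i'\ge1$. So $F_j\in\cS^{-2}$.

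Choose $p_j$ so that $F=F_j+\frac13p_j\chi h_1$ has $\ob(F)=0$. Proposition \ref{prop:psi} gives $p_1=\Psi$. By Lemma \ref{lem:range}, the equation
\[
\cL^0h=F-\nabla^2(\chi\varphi_B)
\]
has a solution near $y=0$ for a suitable $B$.

The four blocks are parallel along radial geodesics. So for $r=|y|>0$, the operator $\cL^0$ acts on the four components of $h$ as $-r\partial_r+\mathcal B(r)$. Conical scaling gives $\partial_r^i\mathcal B=O(r^{-2-i})$ at infinity. The local solution therefore extends to all $r$ and belongs to $\cS^0$.

Take $g^{(j)}=2h$ and $X^{(j)}=-\nabla(\chi\varphi_B)-\mathfrak d^0(2h)$, where $\mathfrak d^0=\lim\mathfrak d$. The final remainder consists of terms of the same kind as the $F_j$.
\end{proof}

Since $\Psi'(-w)\ne0$, the function $p_\ep$ has a simple zero $a_\ep=-w+O(\ep)$, smooth in $\ep$. Let $(g_*,X_*)$ be the formal solution at $a_\ep$, and write $X_*=\ep\nabla f_*$. This pair is close to the model, and $\cE_\ep(g_*,X_*)=O(\ep^{K+1})$.

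\subsection{The linear estimate}
On invariant tensors, viewed on the fixed manifold $M^{(9)}$, define
\begin{align*}
\|h\|_{\mathfrak X}&=\|h\|_{C^{2,1/2}(r\le2)}+\sup_{r\ge1}\big(|h|+r^3|h'|+r^2|h''|\big),\\
\|F\|_{\mathfrak Y}&=\|F\|_{C^{1/2}(r\le2)}+\sup_{r\ge1}r^2|F| .
\end{align*}
Primes denote $r$-derivatives of the four components relative to $g_*$. Let $\cL$ and $\bk_i$ be defined by $(g_*,f_*)$.

\begin{lemma}\label{lem:inverse}
There is a linear map $F\mapsto(h,c_1,c_2,c_3)$ such that
\[
\cL h+c_i\bk_i=F,\qquad\|h\|_{\mathfrak X}+|c|\le N^{C}\|F\|_{\mathfrak Y}
\]
for large $N$. The exponent $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Normalize $\|F\|_{\mathfrak Y}=1$. By Proposition \ref{prop:gap}(c), $-\mathfrak B$ is coercive on invariant tensors orthogonal to the $\bk_i$. The Lax--Milgram lemma gives a solution with $\|h\|_1\le N^C$. Pairing the equation with the $\bk_i$ gives $|c|\le N^C$. Put $F'=F-c_i\bk_i$.

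Bulk directions are tangent to the $U(N)$-orbits. So on $M^{(9)}$ the operator $\cL$ is $\ep\Delta$ plus a first order operator with locally bounded coefficients. Interior estimates in this fixed dimension, applied at scale $\ep$, lose only powers of $N$. For any fixed $R_0$, the density of $\nu$ in $y$ is bounded below on $r^2\le2R_0\ep$. Hence $|h|\le N^C$ on $r^2\le R_0\ep$.

On $M$, Kato's inequality and the decay of the curvature give
\[
\ep\Delta_f|h|\ge-C_1\langle y\rangle^{-2}|h|-|F'| .
\]
Let $\psi=(r^2/(1+r^2))^m$ with $m=C_1+1$. By \eqref{eq:drift}, if $R_0$ is large then
\[
\ep\Delta_f\psi\le-m\langle y\rangle^{-2}\psi\qquad\text{on }r^2\ge R_0\ep .
\]
On this region $N^{-m}\le\psi\le1$. The weak maximum principle in $H^1(\nu)$, with the positive supersolution $\psi$, gives $|h|\le N^C$ everywhere. Schauder estimates then bound $h$ in $C^{2,1/2}(r\le2)$.

For $r\ge1$ the equation is an ODE system
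\[
\ep\,b_2(r)h''-b_1(r)h'=F'+O(r^{-2})h,
\]
with scalar coefficients $b_2\simeq1$ and $b_1\simeq r$. Since $h$ is bounded, $h'$ is obtained by integrating from infinity against the kernel $\exp(-\int b_1/\ep b_2)$. This gives $|h'|\le N^Cr^{-3}$. The equation then gives $|h''|\le N^Cr^{-2}$.
\end{proof}

\subsection{Exact solutions}
For $(h,a,s,c)$ near $(0,a_\ep,0,0)$, put
\[
g=g_{a,\ep}+h,\qquad X=X_{a,\ep}-\mathfrak d(h)+s\nabla(\chi\varphi_1),
\]
where $\mathfrak d$ and $\nabla$ are those of $g_*$. Define
\[
\mathfrak F(h,a,s,c)=(1+c)\,\ep\Ric(g)+\tfrac12\Lie_Xg-g .
\]
We have $\nabla X_*-\mathrm{id}=O(r^{-2})$ and $\partial_aX_{a,\ep}\in\cX^{-1}$. So $\mathfrak F$ maps a neighborhood in $\mathfrak X\times\R^3$ smoothly to $\mathfrak Y$, with second derivative bounded by $N^C$.

At the center, $\mathfrak F=O(\ep^{K+1})$. By \eqref{eq:lin} and Lemma \ref{lem:formal}, its derivative there is
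\[
(h,\dot a,s,c)\mapsto-\tfrac12\cL h-\tfrac\ep3p_\ep'(a_\ep)\dot a\,\chi h_1+s\nabla^2(\chi\varphi_1)+c\,\ep\Ric,
\]
up to an operator of norm $O(\ep^{K+1})$. The last three terms span the $\bk_i$. By Lemma \ref{lem:inverse}, the derivative has a right inverse of norm at most $N^C$.

Fix $K$ large compared with these exponents. The contraction principle gives a zero of $\mathfrak F$ within $\ep^{K/2}$ of the center. It is smooth by elliptic regularity. Put $\hat g=g/(1+c)$. The field $X$ is radial, so $X=\ep\nabla^{\hat g}f$ for some $f$. We have proved the following.

\begin{proposition}\label{prop:exist}
For large $N$ there is a complete $U(N)$-invariant solution of $\Ric+\nabla^2f=2N\hat g$ on $M_{N,w}$, with $|\Rm|=O(r^{-2})$. The pair $(\hat g,f)$ is close to the model. Moreover $\hat g-g_*=O(\ep^{10})$ in $C^2$ and $\ep\nabla f-X_*=O(\ep^{10})$ in $C^1$, in operator norm.
\end{proposition}

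\section{Proof of linear stability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\hat g,f)$ be given by Proposition \ref{prop:exist}. Suppose that $\cL=\ep L_f$ has an eigenvalue $\mu\ge0$ on $\mathcal V$.

\emph{Step 1: a symmetric eigentensor.} The eigenspace is a representation of $U(N)$. By Proposition \ref{prop:gap}(b), it contains only trivial and adjoint summands. Both have nonzero $U(N-1)$-invariant vectors. So there is a $U(N-1)$-invariant $e\in\mathcal V$ with $\|e\|=1$ and $\cL e=\mu e$.

From now on we use setting $1$. In \eqref{eq:k}, take a basis of eigenvectors of $D\Psi(A_*)$. The tensor $e$ is orthogonal to $\Ric$ and to compactly supported Lie derivatives of $\hat g$. Since $\mathfrak B(e)\ge0$, Proposition \ref{prop:gap}(c) gives a basis vector $\dot A$ such that
\begin{equation}\label{eq:v}
v:=\langle e,\chi h_{\dot A}\rangle\qquad\text{satisfies}\qquad|v|\ge c\,\ep^{1/2}.
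\end{equation}
By Lemma \ref{lem:zero}, $D\Psi(A_*)\dot A=\lambda\dot A$ with $\lambda<0$.

We record two estimates. If $F\in\cS$ has bounded coefficients, then $\chi F-F_0\,\ep\Ric$ has pointwise norm at most $C(1+\ep^{-1/2}|y|)$. By Proposition \ref{prop:gap}(a) and $e\perp\Ric$,
\begin{equation}\label{eq:pair}
\langle e,\chi F\rangle=O(1).
\end{equation}
Also, a tensor of bounded operator norm supported in $\{|y|\ge r_0\}$ has $L^2(\nu)$ norm $O(\ep^3)$.

\emph{Step 2: a family through the soliton.} Regard $(g_*,X_*)$ as invariant data in setting $1$, and expand
\[
(g_*,X_*)=(g_{A_*},X_{A_*})+\ep(\dot g,\dot X)+O(\ep^2).
\]
For $A$ near $A_*$, let
\[
F_A=\cE^1(g_A)+D\cE^0_{(g_A,X_A)}(\dot g,\dot X).
\]
Then $F_{A_*}=0$, because $\cE_\ep(g_*,X_*)=O(\ep^2)$. By Lemma \ref{lem:range} and Proposition \ref{prop:psi}, the tensor $F_A+\frac13h_{\Psi(A)}$ lies in $\ker\ob$. So we can solve
\[
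D\cE^0_{(g_A,X_A)}(k_A,Y_A)=-F_A-\tfrac13h_{\Psi(A)}
\]
on the ball, smoothly in $A$, with $(k_{A_*},Y_{A_*})=0$. The family
\[
\tilde g_A=g_*+g_A-g_{A_*}+\ep k_A,\qquad\tilde X_A=X_*+X_A-X_{A_*}+\ep Y_A
\]
equals $(g_*,X_*)$ at $A_*$ and satisfies
\[
\cE_\ep(\tilde g_A,\tilde X_A)=-\tfrac\ep3h_{\Psi(A)}+O(\ep^2).
\]
The error is smooth in $A$. Let $(t,Y)$ be the derivative of the family at $A_*$ in the direction $\dot A$. Then
\begin{equation}\label{eq:quasi}
D\cE_\ep(t,Y)=-\tfrac\ep3\lambda h_{\dot A}+O(\ep^2)\quad\text{in }\cS .
\end{equation}

\emph{Step 3: the sign of $\mu$.} Multiply $(t,Y)$ by $\chi$. The resulting commutators are supported in $\{|y|\ge r_0\}$. Replacing $(g_*,X_*)$ by the exact soliton changes \eqref{eq:quasi} by $O(\ep^{9})$ in operator norm.

Now pair with $e$. By \eqref{eq:lin}, the left side becomes $-\frac\mu2\langle e,\chi t\rangle$, since the Lie derivative drops out. By \eqref{eq:var} and \eqref{eq:pair}, we have $\langle e,\chi t\rangle=v+O(\ep)$. Using \eqref{eq:pair} again on the right side gives
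\[
\mu\,\big(v+O(\ep)\big)=\tfrac23\ep\lambda\,v+O(\ep^2).
\]
By \eqref{eq:v}, this implies $\mu=\frac23\ep\lambda\,(1+o(1))<0$, a contradiction.
\end{proof}

\part{Consequences for the Ricci flow}\label{part:two}

\section{An open set of closed flows}

The argument of this section applies to any nonflat, strictly linearly stable shrinker $(M,g,f)$ with one conical end. The dimension is now fixed.

Normalize $\Ric+\nabla^2f=\frac12g$ and $\mathrm{scal}+|\nabla f|^2=f$, so that $f>0$. Let $\phi_t$ be the flow of $\nabla f/|t|$, with $\phi_{-1}=\mathrm{id}$. For $t\in[-1,0)$, put
\[
\bar g(t)=|t|\,\phi_t^*g,\qquad s=2\big(|t|\,f\circ\phi_t\big)^{1/2}.
\]
The soliton identities and the decay of the curvature give
\[
s^2\ge c|t|,\qquad|\nabla s|\le1,\qquad|\partial_ts|+|\nabla^2s|\le C/s,\qquad|\nabla^j\Rm|\le C_js^{-2-j}.
\]
As $t\uparrow0$, the function $s$ converges to the radial function $r$ of the cone. On $\{r>0\}$, the metric $\bar g(t)$ converges smoothly to the cone metric.

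\subsection{The background flow}
Fix a metric on $Z\setminus\{r<1\}$ that is conical on $\{1\le r\le3\}$. Scale it by $R^2$, and glue it to $\bar g(t)$ across $\{R\le r\le2R\}$. This gives metrics $\Gamma(t)$ on $Z$. The error
\[
\mathcal R=-2\Ric(\Gamma)-\partial_t\Gamma
\]
vanishes on $\{r\le R\}$ and is $O(R^{-2})$, with all its derivatives. The Ricci--DeTurck flow for $\Gamma+h$ is
\begin{equation}\label{eq:rdt}
\partial_th-\Delta_Lh=\mathcal Q(h)+\mathcal R .
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\Gamma(t)$. The term $\mathcal Q(h)$ has the form $h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$, with coefficients smooth in $h$.

Let $\mathcal H_+$ be the finite-dimensional sum of the eigenspaces of $L_f$ with nonnegative eigenvalue, and let $\pi_+$ be the projection onto it. Choose $\sigma\in(0,\frac12)$ so that all other eigenvalues are at most $-2\sigma$.

Suppose an element of $\mathcal H_+$ is orthogonal to $g$ and to all compactly supported Lie derivatives of $g$. Then it lies in $\mathcal V$, so it vanishes by strict stability. Hence there are compactly supported fields $Y_1,\dots,Y_J$ such that $\pi_+g$ and the $\pi_+\Lie_{Y_i}g$ form a basis of $\mathcal H_+$. On $Z$, put $e_0=\Gamma(-1)$ and $e_i=\Lie_{Y_i}g$.

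For a large constant $\Lambda\ll R$, let $\hat s$ be a smooth truncation of $s$ at scale $\Lambda$. It equals $s$ where $s\le\Lambda$, and it equals $2\Lambda$ where $s\ge3\Lambda$ and on the rest of $Z$. The family $\Gamma(t)$ has bounded geometry at scale $\hat s$. Using scale-invariant parabolic H\"older norms on backward cylinders of radius $c\hat s$ in $Z\times[-1,0)$, define
\[
\|h\|_{\mathfrak A}=\sup\hat s^{-2\sigma}|h|_{2+\frac12},\qquad\|F\|_{\mathfrak A'}=\sup\hat s^{2-2\sigma}|F|_{\frac12}.
\]

\begin{lemma}\label{lem:par}
Fix $\Lambda$ large, and let $R$ be large. For every $F\in\mathfrak A'$ and $h_0\in C^{2,1/2}(Z)$, there is a unique $(h,p)\in\mathfrak A\times\R^{J+1}$ with
\[
\partial_th-\Delta_Lh=F,\qquad h(-1)=h_0+p_ie_i .
\]
It satisfies $\|h\|_{\mathfrak A}+|p|\le C(\|F\|_{\mathfrak A'}+\|h_0\|_{C^{2,1/2}})$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
Let $\chi_R$ be a cutoff supported in $\{r\le R\}$ and equal to $1$ on $\{r\le R/2\}$. Put
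\[
\theta=-\log|t|,\qquad u(\theta)=|t|^{-1}(\phi_t)_*(\chi_Rh).
\]
We first prove the estimate on an interval $[-1,t_1]$, assuming $\pi_+u(\theta_1)=0$. Write
\[
m=\|F\|_{\mathfrak A'}+\|h_0\|_{C^{2,1/2}}+\delta_R\|h\|_{\mathfrak A},
\]
where $\delta_R\to0$ as $R\to\infty$.

The tensor $u$ satisfies $\partial_\theta u=L_fu+\tilde F$. The contribution of $F$ to $\tilde F$ is bounded pointwise by $Ce^{-\sigma\theta}\|F\|_{\mathfrak A'}$. The commutator with $\chi_R$ is supported where $f\ge cR^2e^\theta$. For a suitable $\delta_R$, it follows that $\|\tilde F\|_{L^2_f}\le Cme^{-\sigma\theta}$.

Integrating the $\mathcal H_+$ component backward from $\theta_1$ gives $\|\pi_+u\|_{L^2_f}\le Cme^{-\sigma\theta}$. At $\theta=0$ this yields $|p|\le Cm$. Integrating the other component forward then gives
\[
\|u\|_{L^2_f}\le Cme^{-\sigma\theta}.
\]
For any fixed $K$, local parabolic estimates now give $|h|\le C_Km\hat s^{2\sigma}$ on $\{s^2\le2K|t|\}$.

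On the remaining region, use the barrier
\[
\psi=\hat s^{2\sigma}-K|t|\,\hat s^{2\sigma-2},
\]
with $\Lambda^2\ge2K$. There $\frac12\hat s^{2\sigma}\le\psi\le\hat s^{2\sigma}$, and
\[
(\partial_t-\Delta-C\hat s^{-2})\psi\ge(K-C')\,\hat s^{2\sigma-2},
\]
where $C'$ does not depend on $K$ or $\Lambda$. Also $(\partial_t-\Delta-C\hat s^{-2})|h|\le|F|$. Take $K=C'+1$. The maximum principle gives $|h|\le Cm\hat s^{2\sigma}$ everywhere. Schauder estimates give $\|h\|_{\mathfrak A}\le Cm$, and we absorb $\delta_R\|h\|_{\mathfrak A}$.

For zero data, this estimate shows that the linear map $p\mapsto\pi_+u(\theta_1)$ is injective, hence bijective. So the terminal condition can be met for any data. Letting $t_1\uparrow0$ gives existence. Any solution in $\mathfrak A$ has $\|u\|_{L^2_f}=O(e^{-\sigma\theta})$. The same estimate therefore holds with $\theta_1=\infty$, which gives uniqueness.
\end{proof}

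\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $g_0$ be $C^4$-close to $\Gamma(-1)$. Let $\Phi_p$ be the time-one flow of $\sum_{i\ge1}p_iY_i$, and write
\[
(1+p_0)\Phi_p^*g_0-\Gamma(-1)=p_ie_i+h_0(p).
\]
If $g_0$ is close enough and $p$ is small, then $h_0(0)$ and the Lipschitz constant of $h_0$ are small in $C^{2,1/2}$. Since $\hat s$ is bounded above,
\[
\|\mathcal Q(h)-\mathcal Q(h')\|_{\mathfrak A'}\le C(\|h\|_{\mathfrak A}+\|h'\|_{\mathfrak A})\|h-h'\|_{\mathfrak A},\qquad\|\mathcal R\|_{\mathfrak A'}\le CR^{-2}.
\]
Fix $R$ large. Apply Lemma \ref{lem:par} with data $\mathcal Q(h)+\mathcal R$ and $h_0(p)$. This defines a contraction of a small ball in $\mathfrak A\times\R^{J+1}$.

The fixed point solves \eqref{eq:rdt} on $[-1,0)$, with initial metric $(1+p_0)\Phi_p^*g_0$. Up to diffeomorphisms and a parabolic rescaling, it is the Ricci flow of $g_0$.

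The bound on $\|h\|_{\mathfrak A}$ gives $|\Rm|\le C\hat s^{-2}\le C/|t|$. It also shows that $|t|^{-1}(\phi_t)_*(\Gamma+h)\to g$ on compact subsets of $M$. Interior estimates make this convergence smooth. Since $g$ is not flat, (1) and (2) follow.

Away from $\{r=0\}$, the metrics converge smoothly as $t\uparrow0$. Near that set, the limit differs from the cone metric by $O(r^{2\sigma})$. Finally, $\{s\le\delta\}$ has diameter $O(\delta)$ when $|t|\ll\delta^2$. This proves (3).
\end{proof}

\section{Resolutions of the cone}

\subsection{Invariant metrics on the link}
The link is $U(N)/H$, with $H\cong U(N-3)\times\mathbb Z_w\times SO(3)$. Its isotropy representation has three inequivalent summands: the bulk, $\mathrm{Sym}^2_0\R^3$ and the circle. Their dimensions are $d_{\rm b}=6(N-3)$, $d_5=5$ and $d_1=1$. Every invariant metric is
\[
\rho^2g_{\rm b}+\psi^2g_5+\phi^2g_1,
\]
where $g_{\rm b},g_5,g_1$ are the three parts of the metric induced by $\tr(d\omega\,d\omega^*)$.

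The link fibers over the Grassmannian of $3$-planes in $\C^N$, whose Einstein constant is $2N$. The fibers are totally geodesic. O'Neill's formulas \cite[9.36]{Bes} give the Ricci eigenvalues
\[
r_{\rm b}=\frac{2N}{\rho^2}-\frac{2(\phi^2+5\psi^2)}{3\rho^4},\qquad r_5=\frac{c_0}{\psi^2}+\frac{2(N-3)\psi^2}{\rho^4},\qquad r_1=\frac{2(N-3)\phi^2}{\rho^4},
\]
with $c_0>0$.

For the model $g_{A_*}$ we have $\rho^2=\psi^2=1+\frac w3|y|^2$ and
\[
\frac{\phi^2}{\rho^2}=\frac{w^2|y|^2}{3\rho^2+w^2|y|^2}.
\]
By \eqref{eq:close}, the cone $\mathcal C_{N,w}$ therefore satisfies
\begin{equation}\label{eq:ratio}
\frac\psi\rho=1+O(\ep),\qquad\frac{\phi^2}{\rho^2}=\frac w{w+1}+O(\ep).
\end{equation}

\subsection{No invariant expander}

\begin{proof}[Proof of Theorem \ref{thm:res}]
\emph{Step 1: reduction to an ODE.} An isometry is determined by its restriction to an open set. By the Arzel\`a--Ascoli theorem, the stabilizer of a resolution is a closed subgroup of the connected group $U(N)\times\R_+$. If the orbit is countable, the stabilizer is the whole group.

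Suppose this is the case. Rotations and dilations of the cone then extend to $Y$. So $g=g(1)$ is a $U(N)$-invariant expanding soliton,
\[
\Ric+\tfrac12\Lie_Xg=-\tfrac12g,
\]
where $X$ extends $-\frac12r\partial_r$. It is smoothly asymptotic to the cone. Its orbit space is a half-line $s\ge0$, and
\[
g=ds^2+\rho^2g_{\rm b}+\psi^2g_5+\phi^2g_1 .
\]
The Ricci tensor is diagonal, so the circle component of $X$ is a Killing field. We discard it and write $X=\nabla f$.

Let $u_{\rm b},u_5,u_1$ be the logarithmic derivatives of $\rho,\psi,\phi$. Put $m=\rho^{d_{\rm b}}\psi^5\phi\,e^{-f}$ and $\xi=m'/m$. The soliton equations, in the standard variables of \cite{DW}, are
\begin{equation}\label{eq:ode}
u_i'+\xi u_i=r_i+\tfrac12,\qquad\xi'=\tfrac12-\sum_id_iu_i^2 .
\end{equation}
As $s\to\infty$, we have $u_i\to0$ and $\xi\to+\infty$.

Let $U(N)/K$ be the orbit at $s=0$. By the slice theorem, $K/H$ is a finite quotient of a sphere. Its tangent space is a sum of isotropy summands. If it contains the bulk, then $K=U(N)$. So the options are a finite set, the circle, or a space covered by one of
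\[
SU(3)/SO(3),\qquad\R\times SU(3)/SO(3),\qquad\St_N/SO(3).
\]
The last three have $\pi_2=\mathbb Z_2$ and dimension at least $5$, so they are excluded. Two cases remain.
\begin{enumerate}
\item[(i)] No direction collapses, and $u_i(0)=\xi(0)=0$.
\item[(ii)] The circle collapses. Its length is $2\pi\sqrt3\,\phi/w$ and the cone angle is at most $2\pi$, so $0<\phi'(0)\le w/\sqrt3$.
\end{enumerate}

\emph{Step 2: bounds on the ratios.} By \eqref{eq:ode},
\[
\Delta_f\log(\psi/\rho)=r_5-r_{\rm b},\qquad\Delta_f\log(\phi/\rho)=r_1-r_{\rm b}.
\]
At a maximum of either ratio, its square is thus at most $N/(N-3)$. Together with \eqref{eq:ratio}, this shows that both ratios are at most $2$. Hence
\[
r_{\rm b}\ge(2N-16)/\rho^2>0 .
\]
Since $(mu_i)'=m(r_i+\frac12)$, all $u_i$ are positive for $s>0$.

\emph{Step 3: case (i).} Here $\xi\le s/2$. The first equation in \eqref{eq:ode} gives
\[
u_{\rm b}\ge\tfrac s2e^{-1/4}\ge\tfrac s3\qquad\text{on }[0,1].
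\]
So $\xi(1)\le\frac12-d_{\rm b}/27<0$ and $d_{\rm b}u_{\rm b}(1)^2>\frac12$. While $\xi<0$, the function $u_{\rm b}$ increases, and therefore $\xi$ decreases. This contradicts $\xi\to+\infty$.

\emph{Step 4: case (ii).} We study the ratio $Q=\phi/\rho$, as Appleton does for steady solitons in \cite{App}. The function $\eta=\xi-u_1=(\log(m/\phi))'$ satisfies
\[
\eta'=\eta u_1-r_1-d_{\rm b}u_{\rm b}^2-5u_5^2\le\eta u_1 .
\]
If $\eta$ were ever negative, it would stay negative. But $\eta\to+\infty$. So $\eta\ge0$, and $\phi/m$ is nonincreasing.

Let $J=mQ'/Q$ and $j=\rho Q'=J\phi/m$. As long as $Q\le\frac12$,
\[
J'=m(r_1-r_{\rm b})\le-Nm/\rho^2 .
\]
As long as we also have $J\ge0$, it follows that $j'\le-NQ/\rho$. Therefore $(j^2+NQ^2)'\le0$. At $s=0$ we have $Q=0$ and $j=\phi'(0)$. So
\[
Q\le w/\sqrt{3N}<\tfrac12
\]
until $J$ vanishes. After that, $J$ stays negative and $Q$ decreases. Thus $Q\le w/\sqrt{3N}$ everywhere, which contradicts \eqref{eq:ratio} for large $N$.
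\end{proof}

\appendix
\part{Computations for the model metrics}\label{part:app}

\section{Curvature}\label{app:curv}

\subsection{The Gauss and O'Neill formulas}
The second fundamental form of $P_A\subset V$ is
\[
\mathrm{II}(X,X')=-\tfrac13S^{\alpha\beta}\langle\hat A_\alpha X,X'\rangle\hat A_\beta z .
\]
For horizontal fields, the component of $\nabla_XX'$ along $i\hat H_az$ is given by $-\langle i\hat H_aX,X'\rangle$. Write $H=\Pi H\Pi$ for the matrix of $h$. The formulas of Gauss and O'Neill \cite[9.28]{Bes} give
\begin{equation}\label{eq:Rh}
R(h,h)=\tfrac13S^{\alpha\beta}\langle H,\hat A_\alpha\rangle\langle H,\hat A_\beta\rangle+O(|h|^2).
\end{equation}
Indeed, the other terms are bounded multiples of finitely many traces $\tr(HTHT')$ with $T$ and $T'$ bounded.

The tensors $(\ep/3)^{1/2}(E_\alpha\oplus0)$ are orthonormal in setting $0$. So \eqref{eq:Rh} gives the second formula in \eqref{eq:point}.

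For the first formula, note that $dH(v)=\nabla_vh+\Pi'H+H\Pi'$ for horizontal $v$, where $\Pi'=d\Pi(v)$. The three terms are orthogonal. For horizontal $X$, the components of $\Pi'X$ are bounded multiples of $\langle\hat A_\alpha X,v\rangle$ and $\langle i\hat H_aX,v\rangle$. Hence $\sum_v|\Pi'X|^2\le C|X|^2$, summing over an orthonormal basis. The four vertical derivatives of $H$ are $O(|H|)$ by equivariance.

\subsection{Proof of Lemma \ref{lem:lead}}
By (R1), the limit of $\ep$ times a trace is $\frac12\sum_v$, where $v$ runs over a real orthonormal basis of one additional column. Let $X$ be a horizontal vector with no component in that column. Then $\langle\hat A_\alpha X,v\rangle=\langle i\hat H_aX,v\rangle=0$. Only the first term of the Gauss equation survives, and
\[
\ep R(h)\to\hat A(S^{-1}h_{\rm b})| .
\]
Taking $h=g_A$ gives the limit of $\ep\Ric$. The normal part of $z$ is $z^\perp=\hat A(S^{-1}1)z$. So
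\[
\nabla^2(|z|^2/2)=g_A-\hat A(S^{-1}1)|,
\]
and $\cE^0(g_A,X_A)=0$.

Let $z(t)$ be the horizontal geodesic with $z'(0)=v$, and let $X(t)$ lift a parallel field along it. Then $X'=\Pi'X$, which vanishes at $t=0$. Hence
\[
\nabla^2_{v,v}h(X,X)=\langle H''X,X\rangle .
\]
Write $H$ in the form \eqref{eq:form}. The function $\langle HX,X\rangle$ does not depend on the additional column, so the right side is its derivative in the direction $z''(0)=\mathrm{II}(v,v)$.

We have $\frac12\sum_v\mathrm{II}(v,v)=-z^\perp$, while $X_A=z-z^\perp$. So $\ep\Delta-\nabla_{X_A}$ converges to the derivative in the direction $-z$, which is $-\mathcal D$. The same argument applies to functions. \qed

\subsection{Proof of Proposition \ref{prop:psi}}
Let $t_\alpha$ be the trace of $\hat A_\alpha$ over $T_zP_A$. By the Gauss equation and \cite[9.36]{Bes},
\[
3\Ric\equiv S^{\alpha\beta}\big(t_\alpha\hat A_\beta-\hat A_\alpha\circ\hat A_\beta\big)\big|+2\Sigma^{ab}\big(\hat H_a\circ\hat H_b\big)\big| .
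\]
Two kinds of terms have been omitted. One is the Hessian of the logarithm of the orbit volume. The others are products of linear forms $X\mapsto\langle X,Tz\rangle$, with $T$ block diagonal. These vanish on bulk vectors, and on $U$ at $y=0$. Both kinds lie in $\ker\ob$.

For $T=T^0\oplus T^U$ Hermitian, put $\{T\}=\frac13\langle[T]y,y\rangle$. On $P_A$ we have $\frac13\langle Tz,z\rangle=\tau(T^0)+\{T\}$. Hence
\[
S_{\alpha\beta}=\delta_{\alpha\beta}+\{\hat A_\alpha\circ\hat A_\beta\},\qquad\Sigma_{ab}=\delta_{ab}+\{\hat H_a\circ\hat H_b\},
\]
and
\begin{align*}
t_\alpha&=\tr_V\hat A_\alpha-\tfrac13S^{\beta\gamma}\langle\hat A_\alpha\hat A_\beta z,\hat A_\gamma z\rangle\\
&=c\,\tau(E_\alpha)+\{\tau_{\alpha\beta\gamma}\hat A_\beta\hat A_\gamma-\hat A_\beta\hat A_\alpha\hat A_\beta\}+O(|y|^4).
\end{align*}
The constant term has this form by $G$-invariance. It contributes a multiple of
\[
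\hat A(S^{-1}1)|=g_A-\nabla^2(|z|^2/2).
\]
This tensor lies in $\ker\ob$, since $\ob(g_A)=0$. For the same reason, $\ob(\cE^1(g_A))=\ob(\Ric)$. The quadratic term of $t_\alpha$ contributes itself to the $E_\alpha$ component of $3\,\ob(\Ric)$.

It remains to consider
\[
F=\big(-S^{\alpha\beta}\hat A_\alpha\circ\hat A_\beta+2\Sigma^{ab}\hat H_a\circ\hat H_b\big)\big| .
\]
Put $T=2\hat H_a\hat H_a-\hat A_\beta\hat A_\beta$. Then $F_0=T^0=-1$ and $B_F=T^U$. So the $E_\alpha$ component of $-F_0q_A+q_{B_FA}$ is $\{T\circ\hat A_\alpha\}$. The $E_\alpha$ component of $F_2$ is
\[
\{\tau_{\alpha\beta\gamma}\hat A_\beta\hat A_\gamma-2c_{ab\alpha}\hat H_a\hat H_b\}.
\]
The three contributions add up to $\{T_\alpha\}$, with $T_\alpha$ as in \eqref{eq:T}. This is the $E_\alpha$ component of $q_{\Psi(A)}$. \qed

\section{The spectrum of the Stiefel manifold}\label{app:stiefel}

Give $\St_N$ the metric $\tr(d\omega\,d\omega^*)$. Let $C_N$ and $C_3$ be the nonnegative Casimir operators of the actions of $U(N)$ and $U(3)$, for the trace norm. Split $du$ into its bulk part and its $\mathfrak u(3)$ part. The symbols of $C_N$ and $C_3$ are
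\[
\tfrac12|du_{\rm b}|^2+|du_{\mathfrak u(3)}|^2\qquad\text{and}\qquad|du_{\mathfrak u(3)}|^2 .
\]
All three operators are symmetric, so
\[
-\Delta=2C_N-C_3\ge C_N .
\]

By the branching rule, a representation of $U(N)$ occurring in $L^2(U(N)/U(N-3))$ has a highest weight $\lambda$ with at most three positive and three negative entries. Let $m=\sum|\lambda_i|$. Its isotypic component consists of polynomials of degree at most $m$, and on it
\[
C_N=\sum_i\lambda_i(\lambda_i+N+1-2i)\ge m(N-5).
\]
For $m\le4$ we have $C_N=mN+O(1)$ and $C_3=O(1)$. So the eigenvalues of $-\ep\Delta$ are $m+O(\ep)$ for $m\le4$, and at least $\frac52(1-5/N)$ for $m\ge5$.

On $\C$, the operator $-\ep\Delta+y\cdot\partial_y$ has eigenvalue $j$ on Hermite polynomials of degree $j$. Adding the two spectra gives the bounds used in Step 4 of Proposition \ref{prop:gap}.

\end{document}
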